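\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainrestatement}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Zbar}{\overline{\ZZ}}
\newcommand{\Qbr}{\breve{\QQ}_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Xcal}{\mathcal{X}}
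\newcommand{\g}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\title{The Katz--Oort Problem for Families of Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(V\) and \(W\) be the motives of two smooth projective families over a number field, with bases \(S\) and \(T\).
We show that over a sufficiently ramified \(p\)-adic field, the algebraic integral points \(s\) of \(S\) outside a closed set of measure zero have the following property: every isomorphism between \(V_s\) and a fibre \(W_t\), with \(t\in T(\Qbar)\) arbitrary, deforms over \(S\).
Hence if the very general complex fibre of \(V\) does not occur in \(W\), then some fibre over a number field does not occur either.
This extends the existence of abelian varieties over \(\Qbar\) isogenous to no Jacobian to all families, with no hypothesis on monodromy or Hodge numbers.
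\end{abstract}

\maketitle

\section{Introduction}
For \(g\ge 4\), a very general complex abelian variety of dimension \(g\) is isogenous to no Jacobian, because countably many proper subvarieties cannot cover the moduli space.
This argument gives nothing over \(\Qbar\), and Katz and Oort asked whether an example exists there.

The complex argument has little to do with abelian varieties.
It applies to any two families of smooth projective varieties, once an isogeny is understood as a correspondence that induces an isomorphism on rational cohomology.
The arithmetic question therefore makes sense in the same generality:
\begin{quote}
\itshape
If the very general member of one family is isogenous to no member of another, is the same true of some member defined over a number field?
\end{quote}

Fix \(\Qbar\subset\CC\) and a number field \(K\subset\Qbar\).
We use Andr\'e's semisimple category of motives~\cite{And96}.
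Its morphisms are the motivated correspondences, which include all algebraic ones.
They have compatible Betti, de Rham and \'etale realizations, and they can be conjugated by \(\Gal(\Qbar/\QQ)\).

\begin{definition}
A \emph{family of motives} \(V\) on a \(K\)-variety \(S\) is a direct summand of a local system \(R^af_*\QQ(b)\), where \(f\colon X\to S\) is smooth and projective over \(K\), cut out by a projector whose values at the points of \(S(\Qbar)\) are motivated and \(\Gal(\Qbar/K)\)-equivariant.
\end{definition}

Full and primitive cohomology are examples.
We write \(V_\ZZ\) for the lattice cut out in \(V\) by integral cohomology, and \(V_\ell\) for the \(\ell\)-adic realization.
From now on \(V\) and \(W\) are families of motives on \(S\) and \(T\).
We assume that \(S\) is smooth and geometrically irreducible of dimension \(n\), and we fix a smooth model \(\Scal\) of \(S\) over some ring \(\Ocal_K[1/N]\).
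The variety \(T\) is arbitrary.

\begin{definition}
Let \(s\in S(\Qbar)\) and \(t\in T(\Qbar)\).
The \emph{Hodge locus} of a morphism of motives \(\varphi\colon W_t\to V_s\) is the germ at \((s,t)\) of the set of complex points where the flat continuation of \(\varphi\) is a morphism of Hodge structures.
We say that \(\varphi\) \emph{deforms} if every neighbourhood of \((s,t)\) in this locus projects onto a subset of \(S(\CC)\) with nonempty interior.

An \emph{isogeny} is an isomorphism of motives.
The point \(s\) is \emph{exceptional} if for some \(t\in T(\Qbar)\) there is an isogeny \(W_t\to V_s\) that does not deform.
\end{definition}

Our main result is that exceptional points are \(p\)-adically rare.

\begin{theorem}\label{thm:main}
There is an integer \(e_0\) such that the following holds for all but finitely many primes \(p\).
Fix an embedding \(\Qbar\hookrightarrow\Qbar_p\), and let \(L\subset\Qbar_p\) be a finite extension of \(\QQ_p\) that contains \(K\) and has ramification index at least \(e_0\).
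Then the exceptional points in \(\Scal(\Ocal_L)\) lie in a closed subset of measure zero.
\end{theorem}

No condition is placed on the degree, height or reduction of \(t\), or on the degree of the correspondence.
The theorem answers the question above.

\begin{corollary}\label{cor:KO}
Suppose that for very general \(s\in S(\CC)\), the rational Hodge structure \(V_s\) is isomorphic to no \(W_t\) with \(t\in T(\CC)\).
Then there is a Zariski dense set of points \(s\in S(\Qbar)\) of bounded degree such that \(V_s\) is isogenous to no \(W_t\) with \(t\in T(\Qbar)\).
The same conclusion holds whenever \(\dim T\) is less than the generic rank of the period map of \(V\).
\end{corollary}

For example, given any smooth projective family of threefolds over \(\Qbar\) with at most \(100\) parameters, there is a quintic threefold over a number field whose third cohomology is isogenous to that of no member.

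The original question of Katz and Oort was answered conditionally by Chai and Oort~\cite{CO12} and unconditionally by Tsimerman~\cite{Tsi12}, using abelian varieties with complex multiplication.
Masser and Zannier~\cite{MZ20} found examples of bounded degree by combining point counting with the isogeny estimates of Masser and W\"ustholz.
Tsimerman~\cite{Tsi23} extended their method to quotients of abelian varieties of dimension less than \(2g\).
These arguments do not carry over to a general family, where CM points are not expected to be dense and no isogeny estimates are known.

For general families, the specialization theorems of Andr\'e~\cite{And96}, Maulik and Poonen~\cite{MP12}, and Baldi, Binyamini and Urbanik~\cite{BBU26} control, respectively, the motivated, divisor and Hodge classes attached to a single fibre.
Applied to \(S\times T\), they produce good pairs \((s,t)\).
They do not produce one \(s\) that is good for every \(t\).

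\begin{remark}
Under the Hodge conjecture, every isomorphism of rational Hodge structures \(W_t\to V_s\) is an isogeny.
We do not assume this, and we prove nothing about isomorphisms that are not known to be motivated.
Nor do we treat the case in which \(V_s\) is a proper summand of \(W_t\).
\end{remark}

\section{Structure of the proof}
The main difficulty is that \(t\) may be very ramified at \(p\).
There are four steps.
\begin{enumerate}
\item Lemma~\ref{lem:count} treats points \(t\) that are integral and of bounded ramification.
The de Rham class of a morphism is then described by a bounded number of unramified parameters, while each conjugate of \(s\) under inertia imposes a condition.
The comparison of complex and \(p\)-adic Hodge loci follows Maulik and Poonen~\cite{MP12}.
Enlarging the local field until a codimension exceeds a fixed number of parameters is a device used by Lawrence and Venkatesh~\cite{LV20} and, for grand orbits, by Lu~\cite{Lu26}.
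\item In Lemma~\ref{lem:leaves} we split off the homogeneous part of the period image of \(W\), which divides the base into algebraic leaves.
Lemma~\ref{lem:generic} shows that, on the remaining part, isogenies between general fibres have bounded denominators.
\item The inertia conjugates of \(t\) are related to \(t\) by isogenies that are integral away from \(p\).
Taking \(p\)-th powers, as Boxall~\cite{Box95} does for torsion points, turns a large denominator into one of controlled size (Lemma~\ref{lem:powers}).
It follows that the leaf through \(t\) contains an integral point of bounded ramification (Lemma~\ref{lem:ramification}).
\item We apply the first step at that point and transport the resulting deformation back to \(t\).
\end{enumerate}

\section{Period images and ramification bounds}
In this section \(T\) is smooth, geometrically connected and quasi-projective, and the monodromy of \(W_\ZZ\) is trivial modulo \(3\).
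Every subgroup of the monodromy group is then neat.
In particular, it has connected Zariski closure, and its image in any algebraic representation is torsion-free.
We allow \(T\) and \(W\) to be defined over a finite extension \(K'\) of \(K\).

For a vector space, local system or motive \(U\), put
\[
\TT U:=\bigoplus_{0\le a,b\le c}U^{\otimes a}\otimes (U^\vee)^{\otimes b}.
\]
We choose \(c\) so that every connected semisimple subgroup of \(\GL(W_t)\) is the pointwise stabilizer of its invariants in \(\TT W_t\).
This is possible because each such group is defined by its invariant tensors~\cite[Proposition~3.1]{Del82}, and over \(\CC\) there are finitely many of them up to conjugacy.
Let \(H\) be the weight zero part of \(\Hom(\TT W,\TT V)\) on \(S\times T\), and set
\begin{equation}\label{e0}
e_0:=n+\dim T+\operatorname{rank}H.
\end{equation}

\begin{lemma}\label{lem:model}
After enlarging \(K'\) and \(N\), there is a smooth quasi-projective scheme \(\Tcal\) over \(\Ocal_{K'}[1/N]\), whose generic fibre contains \(T\) as a dense open subset, with the following properties for all \(p\nmid N\) and all embeddings \(\Qbar\hookrightarrow\Qbar_p\).
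\begin{enumerate}[(a)]
\item The sheaf \(W_p\) extends to the generic fibre of \(\Tcal\), and is crystalline with respect to the \(p\)-adic completion of \(\Tcal\).
\item If \(t\in T(\Qbar)\) and an open subgroup of the inertia group at \(p\) acts trivially on the \(3\)-adic realization of \(W_t\), then \(t\in\Tcal(\Zbar_p)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Take a smooth projective compactification of \(T\) whose boundary \(\bigcup D_i\) has simple normal crossings, with each \(D_i\) geometrically irreducible.
By neatness, the local monodromy around \(D_i\) is unipotent. Let \(N_i\) be its logarithm.
Choose \(N\) divisible by \(6\) so that the compactification, its relative normal crossings boundary and the smooth projective family over \(T\) spread out over \(\Ocal_{K'}[1/N]\).
Let \(\Tcal\) be the complement of those boundary components for which \(N_i\ne0\).

The sheaf \(W_p\) is unramified along the other components, so it extends by purity of the branch locus.
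It is crystalline over the locus where the family is defined~\cite[Theorem~B]{GR24}, and this locus is dense in the special fibre.
A local system that is crystalline at the generic points of the special fibre of a smooth formal scheme is crystalline~\cite{Moo24}.
This proves (a).

For (b), suppose that \(t\) reduces to a point lying on exactly the components \(D_i\) with \(i\in J\).
By Abhyankar's lemma, inertia acts on the \(3\)-adic fibre through \(\exp(\tau\sum_{i\in J}a_iN_i)\).
Here \(\tau\) is the \(3\)-adic tame character and the \(a_i>0\) are intersection multiplicities.
The hypothesis gives \(\sum a_iN_i=0\).
All elements of the open cone spanned by the \(N_i\) have the same weight filtration~\cite{CK82}, so they all vanish.
Hence \(N_i=0\) for every \(i\in J\).
\end{proof}

Enlarge \(N\) so that it is divisible by the primes ramified in \(K'\), and so that the family defining \(V\) extends to a smooth projective family over \(\Scal\).
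For the rest of the section, fix \(p\nmid N\), an embedding \(\Qbar\hookrightarrow\Qbar_p\), and a field \(L\) as in Theorem~\ref{thm:main}, with ramification index \(e\ge e_0\).
Let \(I\) be the inertia group of \(L\), viewed inside \(\Gal(\Qbar/K')\).
Let \(\Qbr\subset\CC_p\) be the completed maximal unramified extension of \(\QQ_p\).

\begin{lemma}\label{lem:count}
Let \(T_0\subseteq T\) be a smooth locally closed subvariety over \(\Qbar\), and let \(E\ge1\).
There is a closed set \(\Sigma\subset\Scal(\Ocal_L)\) of measure zero with the following property.
Let \(s\in\Scal(\Ocal_L)\setminus\Sigma\) be algebraic, and let \(t\in T_0(\Qbar)\cap\Tcal(\Zbar_p)\) have at most \(E\) conjugates under \(I\).
Then every morphism of motives \(\alpha\colon\TT W_t\to\TT V_s\) deforms in \(S\times T_0\).
\end{lemma}
\begin{proof}
Call a set \emph{definable} if it is definable in the valued field \(\CC_p\) expanded by the Tate series on closed unit polydiscs.
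Such sets have a dimension theory~\cite{CHR22,CHRV23}.
A definable subset of \(\CC_p^d\) has dimension less than \(d\) exactly when it has empty interior, and a nonempty one has dimension zero exactly when it is finite.
Dimension is unchanged by closure, is definable in families, and satisfies the usual formula for fibres.

Let \(\Xcal\) be the \(p\)-adic completion of \(\Scal\times\Tcal\) over the integers of \(\Qbr\).
By Lemma~\ref{lem:model}, the local system \(H_p\) is crystalline on \(\Xcal\).
It is associated with a filtered \(F\)-isocrystal, compatibly with restriction to points; see~\cite[\S1.3]{GY24}.
Let \(H_\dR\) be the resulting filtered bundle with connection on the rigid generic fibre.
Over \(S\times T\) it is the Gauss--Manin bundle with its Hodge filtration~\cite{Sch13}.
Parallel transport converges on each open residue polydisc.

Let \(P\) be the bundle of lines in \(H_\dR\).
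It is a quasi-compact rigid space of dimension \(e_0-1\).
For \(\pi\in P(\CC_p)\), consider the closed polydisc of radius \(p^{-1/(eE)}\) about the base point of \(\pi\).
Let \(Z_\pi\) be the set of points of \(S\times T_0\) in this polydisc at which the parallel transport of \(\pi\) lies in \(\Fil^0\).
Call a point of \(Z_\pi\) \emph{thin} if it has a neighbourhood in \(Z_\pi\) whose image in \(S(\CC_p)\) has empty interior.
Let \(B_\pi\subset S(\CC_p)\) be the image of the set of thin points.
In finitely many affinoid charts, the \(B_\pi\) form a definable family.
Each \(B_\pi\) is covered by countably many definable sets with empty interior, and these are nowhere dense.
By Baire's theorem,
\begin{equation}\label{thin}
\dim B_\pi\le n-1.
\end{equation}
Let \(B'_\pi\) be the union of the sets \(B_\pi\) formed with the finitely many conjugates of \(T_0\) over \(K'\).

Now let \(z=(s,t)\) be as in the statement, with \(s\) any algebraic point of \(\Scal(\Ocal_L)\), and suppose that \(\alpha\) does not deform.
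Then \(\alpha\ne0\).
The point \(z\) has degree at most \(eE\) over \(\Qbr\), so it lies within distance \(p^{-1/(eE)}\) of a \(\Qbr\)-rational point \(z_0\) of \(\Xcal\).
The \(p\)-adic realization of \(\alpha\) is fixed by an open subgroup of the Galois group, so it belongs to \(D_{\mathrm{cris}}(H_{p,z})\).
This \(\Qbr\)-vector space is the parallel transport to \(z\) of the fibre of \(H_\dR\) at \(z_0\).
The \(p\)-adic comparison isomorphism respects cycle classes, products and duality~\cite{BS25}, and hence it respects motivated classes.
Therefore \(\alpha_\dR\) spans the transport of a line \(\pi\in P(\Qbr)\).

We claim that \(z\) is a thin point of \(Z_\pi\).
The class \(\alpha_\dR\) is defined over \(\Qbar\), and it extends to a formal horizontal section at \(z\) with coefficients in \(\Qbar\).
The condition that this section lie in \(\Fil^0\) defines a formal subscheme of \(S\times T_0\) over \(\Qbar\).
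Its base changes to \(\CC\) and \(\CC_p\) are the completions of the Hodge locus of \(\alpha\) and of \(Z_\pi\).
Over either field, all neighbourhoods in an analytic germ have images with nonempty interior in \(S\) exactly when the projection has generic rank \(n\) on some reduced irreducible component.
This condition depends only on the completed local ring, and it is unchanged by extension of an algebraically closed ground field.
The claim follows.

Choose \(\sigma_1,\dots,\sigma_e\) in the absolute Galois group of \(\Qbr\) that induce the \(e\) embeddings of \(L\) over its maximal unramified subfield \(L_0\).
They fix \(\pi\), so
\[
(\sigma_1s,\dots,\sigma_es)\in\Omega:=\bigcup_{\pi'\in P(\CC_p)}(B'_{\pi'})^e.
\]
By~\eqref{thin},
\[
\dim\Omega\le e_0-1+e(n-1)<en.
\]
Each of the finitely many residue discs of \(\Scal(\Ocal_L)\) has coordinates defined over \(L_0\), which identify it with an open subset of \(L^n\cong L_0^{en}\).
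In these coordinates, \(s\mapsto(\sigma_js)_j\) is the restriction of a linear automorphism of \(\CC_p^{en}\).
Thus the points \(s\) under consideration lie in a closed definable subset of \(\CC_p^{en}\) of dimension less than \(en\).

Finally, a closed definable subset of \(\CC_p^d\) of dimension less than \(d\) meets \(L_0^d\) in a null set.
Indeed, its fibres over \(\CC_p^{d-1}\) are finite outside a closed definable set of dimension less than \(d-1\), so Fubini's theorem and induction apply.
\end{proof}

We turn to the Hodge theory of \(W\).
Let \(T_0\subseteq T\) be a smooth irreducible locally closed subvariety over \(\Qbar\) on which the period map of \(W\) has constant rank.
Every irreducible subvariety over \(\Qbar\) has a dense open subset of this kind, because the rank is computed by the Gauss--Manin connection.
We trivialize \(W\) on the universal cover of \(T_0\), and we record a Hodge structure by its homomorphism \(h\) from the circle group \(U(1)\).

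Let \(M\) be the Zariski closure of the monodromy group of \(W|_{T_0}\), and let \(\g\) be its Lie algebra.
By the theorems of Deligne and Andr\'e~\cite{And92}, the connected group \(M\) is semisimple and is normalized by every \(h_t\), and the periods lie in a single orbit \(D\) of \(M(\RR)^+\).
We also use Griffiths' theorem~\cite[Theorems~9.5 and~9.6]{Gri70}: a period map extends to a proper map on a partial compactification of its base, and its image modulo monodromy is a closed analytic set of finite volume.
Thus the closure \(Y\subseteq D\) of the image of the universal cover is an irreducible analytic set.

Let \(M_1\) be the largest connected normal \(\QQ\)-subgroup of \(M\) such that \(M_1(\RR)^+Y=Y\).
Let \(\g_1\) be its Lie algebra, and let \(\g_2\) be the complementary ideal.
Then
\[
D=D_1\times D_2,\qquad Y=D_1\times Y_2,
\]
where \(D_i\) parametrizes the Hodge structures induced on \(\g_i\).
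We regard \(\g_2\) as a variation of Hodge structure on \(T_0\).
It is polarized by the negative of the Killing form, and it has the lattice \(\g_2\cap\operatorname{End}(W_\ZZ)\).
Let \(\Gamma_2\) be its monodromy group.
A \emph{leaf} is a connected component of a fibre of \(T_0(\CC)\to\Gamma_2\backslash D_2\).
An \emph{isomorphism} \(\g_{2,t}\to\g_{2,t'}\) will mean an isomorphism of Lie algebras over \(\QQ\) that respects the Hodge structures.

Such an isomorphism preserves the Killing form, so its norm as a Hodge class is constant.
The theorem of Cattani, Deligne and Kaplan~\cite{CDK95} therefore gives the following.
\begin{equation}\label{cdk}
\parbox{0.85\textwidth}{For each integer \(d\ge1\), the triples \((t,t',\psi)\), where \(\psi\colon\g_{2,t}\to\g_{2,t'}\) is an isomorphism and \(d\psi\) is integral, form an algebraic variety that is finite over \(T_0\times T_0\).}
\end{equation}

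\begin{lemma}\label{lem:leaves}
The following statements hold.
\begin{enumerate}[(a)]
\item Locally on \(T_0\), the image of the period map is the product of an open subset of \(D_1\) and a submanifold of \(D_2\).
In particular, the period map of \(\g_2\) has constant rank.
\item For \(t\in T_0(\CC)\), let \(R_t\) be the set of points \(t'\) for which some isomorphism \(\g_{2,t}\to\g_{2,t'}\) identifies the lattices.
Then \(R_t\) is a union of boundedly many leaves, and the leaves are smooth closed subvarieties of bounded degree.
\item The monodromy of \(W\) along a leaf lies in \(M_1\).
\item There is a number field \(K_0\supseteq K'\) over which \(T_0\) and the subsheaves \(\g_2\otimes\QQ_3\) and \(\g_2\otimes\QQ_p\) are defined.
The group \(\Aut(\CC/K_0)\) permutes the leaves.
\end{enumerate}
\end{lemma}
\begin{proof}
By the constant rank theorem, the local image is a submanifold of \(Y\) of dimension \(\dim Y\).
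It is therefore a local branch of \(D_1\times Y_2\), which proves (a).

By~\eqref{cdk}, the \(R_t\) are the fibres of a closed algebraic subset of \(T_0\times T_0\).
Each is a union of leaves, and its image in \(\Gamma_2\backslash D_2\) is countable.
Its connected components are therefore leaves, and they are smooth by (a).
This proves (b).

The torsion-free discrete group \(\Gamma_2\) acts freely on \(D_2\), so the monodromy of a leaf acts trivially on \(\g_2\).
Its Zariski closure is connected, which gives (c).

For each prime \(\ell\), the arithmetic fundamental group normalizes \(\g\otimes\QQ_\ell\) and permutes its finitely many ideals.
The geometric fundamental group preserves each ideal.
This gives the field \(K_0\).
If \(\g_2\) has trivial monodromy on the smooth locus of an irreducible subvariety, then its period is constant there, by the theorem of the fixed part.
The leaves are thus the maximal irreducible closed subvarieties with this property.
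The property can be tested on \(\g_2\otimes\QQ_3\), so it is preserved by \(\Aut(\CC/K_0)\).
\end{proof}

\begin{lemma}\label{lem:generic}
There is an integer \(m\ge0\) with the following property.
For every \(m'\ge m\), the points \(t\in T_0(\CC)\) that admit an isomorphism \(\psi\colon\g_{2,t}\to\g_{2,t'}\), for some \(t'\in T_0(\CC)\), with \(p^{m'}\psi\) integral and \(p^m\psi\) not integral, are not Zariski dense.
\end{lemma}
\begin{proof}
Consider the group
\[
\Delta:=\{\gamma\in\Aut(\g_2)(\QQ)\mid\gamma Y_2=Y_2\}\supseteq\Gamma_2.
\]
We first show that it is discrete.
Let \(G\) be the identity component of its closure in \(\Aut(\g_2)(\RR)\).
The Lie algebra \(\mathfrak a\) of \(G\) is normalized by \(\Gamma_2\), so it is an ideal of \(\g_2\otimes\RR\).
The rational points \(\Delta\cap G\) are dense in \(G\), so this ideal is defined over \(\QQ\).
Since \(G\) preserves the closed set \(Y_2\), the maximality of \(M_1\) forces \(\mathfrak a=0\).

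Thus \(\Delta\) acts properly discontinuously on \(Y_2\), and it preserves the volume given by the Hodge metric.
Since \(\Gamma_2\backslash Y_2\) has finite volume, the index \([\Delta:\Gamma_2]\) is finite.
Choose \(m\) so that \(p^m\gamma\) is integral at \(p\) for every \(\gamma\in\Delta\).

By~\eqref{cdk}, the triples \((t,t',\psi)\) in the statement form an algebraic variety.
If it dominated \(T_0\) under the first projection, it would have a holomorphic section over some nonempty open set.
Along this section \(\psi\) is flat.
It is therefore given by a single \(\gamma\in\Aut(\g_2)(\QQ)\), which maps a piece of \(Y_2\) of full dimension into \(Y_2\).
Irreducibility gives \(\gamma Y_2=Y_2\).
Then \(p^m\psi\) is integral at \(p\), and it is integral away from \(p\) because \(p^{m'}\psi\) is.
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:powers}
Let \(\|\cdot\|\) be the maximum norm on \(r\times r\) matrices over \(\QQ_p\).
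Suppose that all eigenvalues of \(g\in\GL_r(\QQ_p)\) are congruent to \(1\) modulo \(p^2\), and that \(\|g\|>p^m\), where \(m\ge0\).
Then for some \(k\ge0\),
\[
p^m<\|g^{p^k}\|\le p^{(m+2)r}.
\]
\end{lemma}
\begin{proof}
Since \(g^{p^k}\to1\), there is a largest \(k\) with \(\|g^{p^k}\|>p^m\).
Put \(u:=g^{p^{k+1}}-1\).
Then \(\|u\|\le p^m\), the eigenvalues of \(u\) are divisible by \(p^3\), and
\[
g^{p^k}=\sum_{j\ge0}\binom{1/p}{j}u^j.
\]
By the Cayley--Hamilton theorem, \(u^j=\sum_i c_{ij}u^i\), where \(0\le i\le\min(j,r-1)\) and \(c_{ij}\) is an integral form of degree \(j-i\) in the eigenvalues.
The binomial coefficient has valuation \(-j-v_p(j!)\ge-2j\).
So the entries of the term indexed by \((i,j)\) have valuation at least
\[
3(j-i)-mi-2j=(j-i)-(m+2)i\ge-(m+2)r.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ramification}
There are a dense open subset \(T_0^\circ\subseteq T_0\) over \(\Qbar\) and an integer \(E\) with the following property.
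Let \(s\in\Scal(\Ocal_L)\) be algebraic, let \(t\in T_0^\circ(\Qbar)\), and suppose that there is an isogeny \(\varphi\colon W_t\to V_s\).
Then the leaf through \(t\) contains a point of \(T_0(\Qbar)\cap\Tcal(\Zbar_p)\) with at most \(E\) conjugates under \(I\).
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:generic} with \(m'=m+(m+2)\dim\g_2\).
Let \(T_0^\circ\) be the complement of the Zariski closure of the algebraic points in the resulting set.
Below, \emph{bounded} means bounded independently of \(s\), \(t\) and \(\varphi\).

Let \(I_1\subseteq I\) be the subgroup that fixes \(K_0\) and acts trivially on \(V_{s,\ZZ}/p^2\).
Its index is bounded.
For \(\sigma\in I_1\) we have \(\sigma s=s\), so conjugation gives an isogeny \(\varphi^\sigma\colon W_{\sigma t}\to V_s\).
Put
\[
\psi_\sigma:=(\varphi^\sigma)^{-1}\circ\varphi\colon W_t\to W_{\sigma t}.
\]
This is an isomorphism of rational Hodge structures, and its \(\ell\)-adic realization is
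\begin{equation}\label{psi}
\psi_{\sigma,\ell}=\sigma\circ g_{\sigma,\ell}^{-1},\qquad g_{\sigma,\ell}:=\varphi^{-1}\circ\sigma\circ\varphi.
\end{equation}
In the first formula, \(\sigma\) is the natural isomorphism between the \'etale fibres at \(t\) and \(\sigma t\), which identifies their lattices.

For \(\ell\ne p\), good reduction at \(s\) gives \(g_{\sigma,\ell}=1\).
Thus \(\psi_\sigma\) identifies the lattices away from \(p\).
Taking \(\ell=3\) and using Lemma~\ref{lem:leaves}(d), we see that conjugation by \(\psi_\sigma\) is an isomorphism \(\g_{2,t}\to\g_{2,\sigma t}\).
Now~\eqref{psi} with \(\ell=p\) shows that conjugation by \(g_{\sigma,p}\) preserves \(\g_{2,t}\otimes\QQ_p\).
We obtain a representation \(\rho\) of \(I_1\) on this space, with all eigenvalues congruent to \(1\) modulo \(p^2\).
Let \(\Lambda\) be the lattice in this space, and measure norms in a basis of \(\Lambda\).
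The isomorphism \(\g_{2,t}\to\g_{2,\sigma t}\) then has denominator exactly \(\|\rho(\sigma)^{-1}\|\).

Suppose that \(\|\rho(\sigma)^{-1}\|>p^m\) for some \(\sigma\).
By Lemma~\ref{lem:powers}, a power of \(\sigma\) gives an isomorphism whose denominator exceeds \(p^m\) and divides \(p^{m'}\).
This contradicts \(t\in T_0^\circ\).
Hence
\[
p^m\Lambda\subseteq\rho(\sigma)\Lambda\subseteq p^{-m}\Lambda\qquad\text{for all }\sigma\in I_1,
\]
and the stabilizer \(I_2\) of \(\Lambda\) has bounded index.
For \(\sigma\in I_2\) we have \(\sigma t\in R_t\).

Let \(F\) be the leaf through \(t\).
By Lemma~\ref{lem:leaves}(d), it is defined over \(\Qbar\), and \(\sigma F\) is the leaf through \(\sigma t\).
By Lemma~\ref{lem:leaves}(b), the stabilizer \(I_3\subseteq I_2\) of \(F\) has bounded index in \(I\).
Let \(k\subset\Qbar\) be its fixed field, with the \(p\)-adic valuation.

The set \(F(\Qbar)\cap\Tcal(\Zbar_p)\) contains \(t\), by Lemma~\ref{lem:model}(b) and the isogeny \(\varphi\).
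Since \(F\) has bounded degree, this set is defined by a quantifier-free formula of bounded length in the language of valued fields, with parameters in \(k\).
It therefore contains a point of bounded degree over \(k\).
Otherwise, an ultraproduct of counterexamples would give a formula over a nontrivially valued field \(k^*\) that has a solution in an algebraically closed valued extension but none in \(\overline{k^*}\).
This is impossible by Robinson's model completeness theorem for algebraically closed valued fields.
A point of bounded degree over \(k\) has boundedly many conjugates under \(I\).
\end{proof}

\section{Proof of the main theorem}
\begin{mainrestatement}[restated]
There is an integer \(e_0\) such that the following holds for all but finitely many primes \(p\).
Fix an embedding \(\Qbar\hookrightarrow\Qbar_p\), and let \(L\subset\Qbar_p\) be a finite extension of \(\QQ_p\) that contains \(K\) and has ramification index at least \(e_0\).
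Then the exceptional points in \(\Scal(\Ocal_L)\) lie in a closed subset of measure zero.
\end{mainrestatement}
\begin{proof}
Partition \(T_{\Qbar}\) into finitely many smooth connected quasi-projective subvarieties, and replace each by a connected finite \'etale cover that trivializes \(W_\ZZ/3\).
An isogeny that deforms over one of these covers also deforms over \(T\).
We may therefore assume that \(T\) satisfies the hypotheses of the previous section.
Choose \(e_0\) by~\eqref{e0}, and fix \(p\nmid N\) and \(L\) as there.

By Noetherian induction, \(T(\Qbar)\) is covered by finitely many of the sets \(T_0^\circ\) provided by Lemma~\ref{lem:ramification}.
This covering may depend on \(p\).
That is harmless, since the integral model \(\Tcal\) and the number \(e_0\) depend only on the ambient families.
For each \(T_0\), apply Lemma~\ref{lem:count} with the integer \(E\) from Lemma~\ref{lem:ramification}.
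Let \(\Sigma\) be the union of the resulting closed null sets.

Let \(s\in\Scal(\Ocal_L)\setminus\Sigma\) be algebraic, and let \(\varphi\colon W_t\to V_s\) be an isogeny.
We must show that \(\varphi\) deforms.
Choose \(T_0\) with \(t\in T_0^\circ\), let \(F\) be the leaf through \(t\), and let \(u\in F\) be the point given by Lemma~\ref{lem:ramification}.

We first construct a morphism at \((s,u)\).
Consider the subvariation
\[
A:=(\TT W)^{M_1}
\]
on \(T_0\).
Its Hodge structure depends only on the \(D_2\)-component of the period.
By Lemma~\ref{lem:leaves}(c), its fibres over \(F\) consist of invariants of \(\pi_1(F)\).
For any smooth projective family over \(F\), the invariants in the cohomology of a fibre are the image of the cohomology of a smooth compactification of the total space, and the kernel of this restriction map is independent of the fibre.
Hence the \(\pi_1(F)\)-invariants in \(\TT W_u\) and in \(\TT W_t\) are submotives, and parallel transport between them is an isomorphism of motives; see~\cite[\S5]{And96}.
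By semisimplicity, there is a morphism \(\beta\colon\TT W_u\to\TT W_t\) whose restriction to \(A_u\) is parallel transport along \(F\).
Since \(s\notin\Sigma\), the morphism
\[
\alpha:=(\TT\varphi)\circ\beta\colon\TT W_u\to\TT V_s
\]
deforms in \(S\times T_0\).

We now return to \(t\).
Use \(\varphi\), a path in \(F\), and parallel transport to identify the fibres of \(V\) near \(s\), and the fibres of \(W\) near \(t\) and \(u\), with \(W_t\).
Then \(h_s=h_t=:h\).
Let \((s',u')\) be a point of the Hodge locus of \(\alpha\) close to \((s,u)\).
The period map of \(\g_2\) has constant rank, and \(t\) and \(u\) lie on a connected fibre of it.
Its image germs at \(t\) and at \(u\) therefore coincide.
So there is a point \(t'\in T_0(\CC)\), close to \(t\), with the same period in \(D_2\) as \(u'\).

The actions of \(h_{t'}\) and \(h_{u'}\) on \(A\) agree.
Since \(\alpha\) is a morphism of Hodge structures at \((s',u')\), they also agree with the action of \(h_{s'}\).
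The pointwise stabilizer of \(A\) is \(M_1\), so
\begin{equation}\label{agree}
h_{s'}(z)\in h_{t'}(z)M_1(\RR)\qquad\text{for all }z\in U(1).
\end{equation}
Write \(h_{t'}=aha^{-1}\) with \(a\in M(\RR)\) close to \(1\).
By~\eqref{agree}, the homomorphism \(a^{-1}h_{s'}a\) takes values in the fixed Lie group \(M_1(\RR)h(U(1))\), and it is close to \(h\).
Homomorphisms from a compact group to a Lie group are locally rigid, so it is conjugate to \(h\) by an element of that group close to \(1\).
Since \(h(U(1))\) centralizes \(h\), this element can be taken in \(M_1(\RR)^+\).
As \(M_1\) is normal in \(M\), we obtain
\[
h_{s'}=b\,h_{t'}\,b^{-1}\qquad\text{with }b\in M_1(\RR)^+\text{ close to }1.
\]
Thus \(h_{s'}\) is a point of \(D\) close to \(h\), with the same \(D_2\)-component as \(h_{t'}\).
By Lemma~\ref{lem:leaves}(a), it is the period of a point \(t''\in T_0(\CC)\) close to \(t\).
This says that \((s',t'')\) lies in the Hodge locus of \(\varphi\).

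We have shown that the projection to \(S\) of any neighbourhood of \((s,t)\) in the Hodge locus of \(\varphi\) contains the projection of some neighbourhood of \((s,u)\) in the Hodge locus of \(\alpha\).
The latter has nonempty interior, so \(\varphi\) deforms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KO}]
If an isogeny deforms, then for all \(s'\) in a nonempty open subset of \(S(\CC)\), the Hodge structure \(V_{s'}\) is isomorphic to a fibre of \(W\).
The first hypothesis excludes this.
So does the second, because the periods of such \(V_{s'}\) lie in countably many rational translates of holomorphic images of manifolds of dimension at most \(\dim T\).
In both cases, it suffices to find a Zariski dense set of points of bounded degree that are not exceptional.

Choose \(p\) and \(L\) as in Theorem~\ref{thm:main} with \(\Scal(\Ocal_L)\ne\varnothing\).
The theorem gives a nonempty open set \(U\subseteq\Scal(\Ocal_L)\) with no exceptional point.
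Choose an \'etale \(K\)-morphism \(q\) from a dense open subset of \(S\) to \(\mathbb A^n\), and a number field \(K_1\supseteq K\) that is dense in \(L\).
Since \(q\) is a local homeomorphism on \(L\)-points, the points \(s\in U\) with \(q(s)\in K_1^n\) are dense in \(U\).
They are therefore Zariski dense in \(S\), and their degrees over \(K\) are at most \([K_1:K]\deg q\).
\end{proof}

\end{document}
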